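\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\LL}{\breve L}
\newcommand{\OO}{\breve O}
\newcommand{\EE}{\mathfrak E}
\newcommand{\Ap}{\mathscr A}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}
\title[Local-global principle]{Local-global principle for almost simple groups over function fields of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

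\begin{abstract}
Let $F$ be the function field of a curve over a $p$-adic field, with $p$ arbitrary. We determine the isogeny types of absolutely almost simple groups whose torsors over such fields satisfy the Hasse principle for discrete valuations. The principle holds unless the group is of outer type and its fundamental group has an element of order $4$. For each remaining type it fails over a rational function field.
\end{abstract}
\maketitle

Over a number field, the Hasse principle for torsors holds for simply connected groups (Kneser, Harder, Chernousov). It also holds for adjoint groups and for absolutely almost simple groups of every isogeny type (\cite[Corollaire 5.4]{San}).

Let $K$ be a $p$-adic field and $F$ the function field of a curve over $K$. Let $\Omega_F$ be the set of divisorial discrete valuations of $F$, that is, those given by codimension one points of normal proper models of $F$ over $O_K$. We say that an $F$-group $G$ \emph{satisfies the Hasse principle} if
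$$H^1(F,G)\to\prod_{v\in\Omega_F}H^1(F_v,G)$$
has trivial kernel. Colliot-Th\'el\`ene, Parimala and Suresh conjectured this for semisimple simply connected groups and proved it for most quasi-split ones (\cite[Conjecture 2]{CTPS}). After work of Hu, Preeti and Parimala--Preeti--Suresh (\cite{Hu}, \cite{Pr}, \cite{PPS}), Parimala and Suresh proved it for simply connected classical groups when $p$ is good (\cite{PS}; see also \cite{PS2}). Gille and Parimala treated the companion conjecture on flag varieties when $p$ does not divide the order of the automorphism group of the root system (\cite{GP}). Barlow asked whether adjoint groups satisfy the Hasse principle, and proved it for a class of classical groups with $p\ne2$ (\cite{Ba}).

In this paper we remove from the theorem of \cite{PS} on torsors the hypotheses on $p$ and on the type, and we find how far simple connectedness can be dropped. The answer differs from the one over number fields.

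Below, \emph{almost simple} means absolutely almost simple. Call such a group $G$ \emph{critical} if it is of outer type and $\pi_1(G)$ has an element of order $4$. Then $\pi_1(G)$ is cyclic, and a quadratic extension $F'/F$ acts on it by $-1$. A generator and the element of order $2$ give Tits algebras $A_G\in\Br(F')$ and $D_G\in\Br(F)$. There are two families:
\begin{itemize}
\item $G$ is the quotient of $SU(B,\tau)$, $\deg B=n$, by its central subgroup of order $d$, with $4\mid d$. Here $A_G=\frac nd[B]$ and $D_G$ is the discriminant algebra.
\item $G=PGO^+(B,\tau)$ is of type $^2\!D_n$ with $n$ odd. Here $A_G$ is the Clifford algebra and $D_G=[B]$.
\end{itemize}

\begin{theorem}[cf.\ \S\ref{s-dvr}]\label{main}
Let $p$ be any prime and $G$ an almost simple group over $F$. If $G$ is critical, assume that $D_G=0$ or that $A_G$ has odd order. Then $G$ satisfies the Hasse principle.
\end{theorem}

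\begin{theorem}[cf.\ \S\ref{s-ex}]\label{sharp}
For every critical isogeny type there are a $p$-adic field $K$ and a group of that type over $K(t)$ which does not satisfy the Hasse principle. For the adjoint types $^2\!A_{4k-1}$ and $^2\!D_{2k+1}$, $k\ge1$, the field $K$ can be any $p$-adic field.
\end{theorem}

Theorem \ref{main} has the following consequences.

\begin{cor}[cf.\ \S\ref{s-dvr}]\label{cor}
Let $p$ be any prime.

(i) Every semisimple simply connected $F$-group satisfies the Hasse principle.

(ii) So does every adjoint $F$-group with no factor of type $^2\!A_{4k-1}$ or $^2\!D_{2k+1}$.

(iii) Two quadratic forms over $F$ with the same discriminant which are similar over every $F_v$ are similar over $F$.
\end{cor}

The paper is organised around the completions $L$ of $F$ at real valuations with value group $\Z^2$. In \S\ref{s-fields} and \S\ref{s-lang} we study their cohomology and division algebras. In \S\ref{s-rost} we show that the Rost invariant is injective over $L$, however wildly the group is ramified. The argument follows the Bruhat--Tits proof of Kneser's theorem. It uses a central extension, as in Gille's study of the Rost invariant (\cite{G00}), and treats the two coordinates of the value group in turn, as in the classification of commuting triples (\cite{BFM}). In \S\ref{s-norm} and \S\ref{s-R} we prove that $G(L)/R$ is trivial for the groups in Theorem \ref{main}. In \S\ref{s-patch} we deduce a local-global principle for all real valuations; the role of $R$-equivalence in patching is known from \cite{CT6} and \cite{GP}. In \S\ref{s-dvr} we pass to discrete valuations. The examples of \S\ref{s-ex} are detected by a reciprocity law, as in \cite{CTPS2}. They are related to the known non-rational adjoint groups of types $^2\!A_n$ and $^2\!D_n$ (\cite{Me2}, \cite{PrS}). Local fields of positive characteristic are not treated.

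\section{Preliminaries}\label{s-pre}

All ground fields have characteristic $0$, and $H^3(k)=H^3(k,\Q/\Z(2))$. For $G$ almost simple and simply connected, $r:H^1(k,G)\to H^3(k)$ is the Rost invariant (\cite[Part II]{GMS}). It is compatible with twisting, so it is injective once its kernel is trivial for all forms of $G$. For $SL_n(D)$ it is $c\mapsto\pm[D]\cup(c)$. The maps
\begin{equation}\label{kato}
\Br(F)\to\prod_{v\in\Omega_F}\Br(F_v),\qquad H^3(F)\to\prod_{v\in\Omega_F}H^3(F_v)
\end{equation}
are injective, including on $p$-primary parts (\cite{Li}, \cite[Proposition 5.2]{Ka}).

Let $H$ be a reductive $k$-group with simply connected derived group $H'$. Let $f:H\to C=H/H'$ be the quotient and $\partial:C(k)\to H^1(k,H')$ the boundary map. The geometric simple factors of $H'$ define an \'etale $k$-algebra $A$, and we have $r:H^1(k,H')\to H^3(A)$. Let $e$ be a cocharacter of $C$ defined over a finite extension $M$. On each simple factor, $e$ determines a coweight modulo coroots, represented by $0$ or by a minuscule fundamental coweight. The Tits algebras of the corresponding weights form a class $\beta(e)\in\Br(M\otimes A)$. The map $\partial$ factors through the cohomology of the centre, where $r$ is a cup product with the Tits class (\cite{MPT}, \cite{GM}). Hence $r\partial$ is a homomorphism, and for $m\in M^*$
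\begin{equation}\label{centre}
r\partial\bigl(N_{M/k}\,e(m)\bigr)=\epsilon\,\cores_{M\otimes A/A}\bigl(\beta(e)\cup(m)\bigr).
\end{equation}
Here $\epsilon$ is, on each factor, a fixed integer prime to the order of its centre.

Let $G=G^{sc}/\mu$ be almost simple. The Galois group acts on $\pi_1(G)$ through a group with cyclic Sylow subgroups. By \cite[\S3]{CT} and the Endo--Miyata theorem there is a central extension
\begin{equation}\label{res}
1\to T\to H\to G\to1
\end{equation}
with $H'=G^{sc}$, $C$ quasi-trivial, and $T$ a direct factor of a quasi-trivial torus. Then $H(k)\to G(k)$ is onto and $H^1(k,\mu)=C(k)/f(T(k))$. A class in $H^1(k,G^{sc})$ dies in $H^1(k,G)$ if and only if it lies in $\partial C(k)$. Let $\psi:H^1(k,\mu)\to H^3(k)$ be induced by $r\partial$. An element $\lambda\in\pi_1(G)$ defined over $M$ lifts to a cocharacter $e$ of $C_M$. We write $\beta_\lambda=\beta(e)$, which is additive in $\lambda$. The class of $e(m)$ is the Kummer class $\lambda_*(m)\in H^1(M,\mu)$.

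\begin{lemma}\label{gen}
Let $\pi$ be a cyclic group of even order on which a quadratic extension $k'/k$ acts by $-1$, and let $\mu=\pi(1)$. Let $\lambda$ be a generator and $\lambda_0$ the element of order $2$. Then every element of $H^1(k,\mu)$ is $\cores_{k'/k}\lambda_*(z)+\lambda_{0*}(c)$ with $z\in k'^*$, $c\in k^*$.
\end{lemma}
\begin{proof}
The map $\Z[\Gal(k'/k)]\oplus\Z\to\pi$ given by $\lambda,\lambda_0$ is onto, also on invariants. Its kernel has trivial $H^1$, so it is a permutation lattice. Now apply Hilbert 90.
\end{proof}

For $G$ almost simple and simply connected, Brylinski and Deligne construct a canonical central extension $\tilde G$ of $G$ by the Zariski sheaf $K_2$ (\cite[\S\S4, 11]{BD}). It gives a central extension of $G(k')$ by $K_2(k')$, functorial in the field $k'$. It splits uniquely over unipotent subgroups, and it is Matsumoto's extension if $G$ is split.

\begin{lemma}[cf.\ \cite{G00}]\label{delta}
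Let $k'/k$ be Galois and $z$ a cocycle in $G(k')$, with boundary $\delta(z)\in H^2(\Gal(k'/k),K_2(k'))$. If $n\,r(z)=0$, then $n\,\delta(z)=0$.
\end{lemma}
\begin{proof}
Let $X$ be the torsor of $z$. For $V=X\times G^i$ we have $H^0(V,K_2)=K_2(k)$, and $H^1(V,K_2)$ injects into $H^1(\bar V,K_2)$. The index of $H^1(X,K_2)$ in $H^1(\bar X,K_2)=\Z$ is the order of $r(z)$ (\cite[Part II, \S\S6--9]{GMS}). So there is a $K_2$-torsor $\mathscr T$ on $X$ of geometric class $n$, and the action of $G$ lifts uniquely to an action on $\mathscr T$ of the $n$-th Baer multiple of $\tilde G$. A point of $\mathscr T(k')$ above the base point of $X(k')$ gives a cocycle lifting $z$.
\end{proof}

A field is \emph{good} if its cohomological dimension is at most $2$ and, over all its finite extensions, index equals period and $H^1$ of simply connected groups is trivial. We use the following known results.

\begin{theorem}\label{cd2}
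Let $\mathrm{cd}(k)\le2$ and let $G$ be almost simple and simply connected over $k$.

(i) Reduced norms over $k$ are surjective. If index equals period for $2$- and $3$-primary classes over all finite extensions and $G$ is not of type $E_8$, then $H^1(k,G)=1$ (\cite[Theorem 1.2]{CGP}).

(ii) A torsor under split $E_8$ which is trivial over a cyclic extension of degree $2$, $3$ or $5$ is trivial (\cite[\S IV]{G01}).

(iii) If $k$ is good and $G$ is isotropic, then $G(k)$ is generated by its relative root groups (\cite[Corollary 4.6]{CGP}; see also \cite{Ce}).

(iv) If $k$ is good, then a flag variety has a $k$-point as soon as the Tits algebras of the fundamental weights spanning its geometric Picard group are trivial (\cite[Lemma 2.2(vi), Theorem 3.8]{BCS}).
\end{theorem}

We write $RG(k)$ for the normal subgroup of elements $R$-equivalent to $1$. It is open if $G$ is reductive and $k$ is complete, since $G$ is unirational. If $g\in G_{ad}(k)$ and $h\in RG_{ad}(k)$, then the canonical lift of $[g,h]$ lies in $RG^{sc}(k)$. For $f:H\to C$ as above and $M/k$ finite, the norm principle of Gille and Merkurjev (\cite{Me1}) says that
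\begin{equation}\label{np}
N_{M/k}\bigl(f(RH(M))\bigr)\subset f(RH(k)).
\end{equation}

\section{Completions at non-divisorial valuations}\label{s-fields}

Let $L$ be the completion of $F$ at a non-trivial real valuation $v\notin\Omega_F$ whose ring contains $O_K$. By Abhyankar's inequality, the residue field $\kappa$ is algebraic over $\mathbb F_p$ and the value group $\Gamma$ has rational rank $2$ or $1$. Borrowing Berkovich's terms, we call $L$ a field of \emph{type $3$} in the first case and of \emph{type $4$} in the second. Finite extensions have the same type. In type $3$, $\Gamma\simeq\Z^2$, $\kappa$ is finite and $L$ is defectless (\cite{Ku}); we then identify $\Lambda^2\Gamma$ with $\Z$.

Let $L'$ be the maximal unramified extension of $L$, let $\LL$ be its completion, and let $\Delta=\Gal(L'/L)$. The fields $L'$ and $\LL$ have the same Galois theory as the strict henselization of $F$ at $v$. That field is algebraic over $K^{nr}(t)$, so it is $C_2$ by Lang's theorem. Hence $L'$ and $\LL$ have cohomological dimension at most $2$, and they satisfy the index hypothesis of (\ref{cd2})(i) by \cite[Appendix]{Ar}.

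Let $\omega:K_2(L')\to\Lambda^2\Gamma$ be the map $\{a,b\}\mapsto v(a)\wedge v(b)$. We use the same notation over $\LL$.

\begin{prop}\label{h3}
The map $\omega$ induces $H^3(L)\simeq H^1(\Delta,\Lambda^2\Gamma\otimes\Q/\Z)$. In type $4$, $\mathrm{cd}(L)\le2$. In type $3$, $H^3(L)=\Q/\Z$, restriction to a finite extension is multiplication by $\pm$ its degree, and corestriction is bijective.
\end{prop}
\begin{proof}
By Hochschild--Serre and Merkurjev--Suslin, $H^3(L)=H^1(\Delta,K_2(L')\otimes\Q/\Z)$. The kernel of $\omega$ is a quotient of $U\otimes L'^*$, where $U$ is the group of units of $L'$. The functor $H^1(\Delta,-)$ is right exact on torsion modules, and $L'^*$ is a quotient of a sum of permutation modules. So it suffices that $H^1(\Delta',U/U^n)=0$ for open subgroups $\Delta'$. This follows from $H^1(\Delta',U)=H^2(\Delta',U)=0$ and $\mathrm{cd}(\Delta')\le1$.

In type $4$ we get $H^3(M)=0$ for all finite $M/L$, so $\mathrm{cd}(L)\le2$. In type $3$, restriction is multiplication by $\pm ef=\pm[M:L]$. It is onto, so the formula $\cores\circ\mathrm{res}=[M:L]$ gives $\cores=\pm1$.
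\end{proof}

\begin{lemma}\label{descent}
Let $\alpha\in\Br(L)$ have prime order $\ell$. If the index of $\alpha_{L'}$ divides $\ell$, then $\alpha$ has index $\ell$.
\end{lemma}
\begin{proof}
Take an unramified extension $M/L$ of degree $n$, and let $D$ be the division algebra of $\alpha_M$. For $M$ large, $\deg D$ divides $\ell$ and $v(\Nrd D^*)=\Gamma$, by (\ref{cd2})(i). Represent $\alpha$ by $\bigoplus_{i<n}Dy^i$, where $y$ normalises $D$, induces a generator $\rho$ of $\Gal(M/L)$, and $b=y^n\in D^*$. Units are norms in unramified extensions. If $D=M$, then $\alpha=(M/L,\rho,b)$ and $\ell v(b)=nv(c)$ for some $c\in L^*$. So $L(\sqrt[\ell]c)$ splits $\alpha$.

Let $\deg D=\ell$. There is a field $E\subset D$ of degree $\ell$ over $L$ which contains $b$, commutes with $y$, and makes $EM$ a maximal subfield. If $b\notin M$, take the fixed field of $y$ in $M(b)$. Otherwise take a maximal subfield of the fixed algebra of $y$ in $D$. Then $\alpha_E=(EM/E,\rho,b)$. Its corestriction $\ell\alpha$ vanishes, so $\ell v(b)\in n\Gamma$. Multiplying $y$ by an element of $D^*$ of value $-v(b)/n$, we make $b$ a unit. The field $E$ attached to this new $y$ splits $\alpha$.
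\end{proof}

\begin{prop}\label{serre}
Let $k$ be $L'$, $\LL$ or a field of type $4$. Then $H^1(k,G)=1$ for every semisimple simply connected $G$.
\end{prop}
\begin{proof}
By (\ref{h3}), (\ref{descent}) and (\ref{cd2})(i), only split $E_8$ remains. Let $k_\infty$ be the union of all towers of cyclic extensions of $k$ of degrees $2,3,5$. Then $k_\infty^*$ is divisible by $30$. Let $\ell\in\{2,3,5\}$. If $\ell\ne p$, then $\mathrm{cd}_\ell(k_\infty)=0$. If $\ell=p$, the completion of $k_\infty$ is perfectoid, so $\mathrm{cd}_p(k_\infty)\le1$ by tilting. Thus $H^1(k_\infty,E_8)=1$ (\cite[\S4.4]{Se}), and we descend the tower by (\ref{cd2})(ii).
\end{proof}

\section{Bounded subgroups and division algebras over fields of type 3}\label{s-lang}

From here to the end of \S\ref{s-R}, $L$ is of type $3$, $q=|\kappa|$, $\sigma$ is the Frobenius of $\LL$, and $\OO$ is the valuation ring of $\LL$. In this section we prove a form of Lang's theorem and deduce that index equals period over $L$.

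Let $G\subset GL(V)$ be semisimple over $L$ and $P\subset G(\LL)$ a bounded open subgroup. Choose a $P$-invariant ultrametric norm on $V_{\LL}$, also $\sigma$-invariant if $P$ is $\sigma$-stable. Let $\EE$ be the ring of endomorphisms of norm $\le1$ and $\EE^+$ the ideal of those of norm $<1$. For large $r$, the group $P_r=G(\LL)\cap(1+p^r\EE)$ is normal in $P$. The logarithm makes $P_r/P_{r+1}$ an $\OO$-module.

Finitely generated subrings of $\EE/p^r$ are finite. Indeed $\EE/\EE^+$ is finite-dimensional over $\bar\kappa$. So such a subring meets $\EE^+/p^r\EE$ in an ideal of finite index, which is finitely generated and hence nilpotent. In particular $P/P_r$ is locally finite.

Suppose that $P$ is $\sigma$-stable. Then $\sigma$ has finite orbits on $\EE/p^r$. For $n\ge1$, the map $\sigma^n-1$ is onto on $P_r/P_{r+1}$: if $\sigma^{nj}$ fixes $x$ and $\sigma^{nj}(a)-a=1$ with $a\in W(\bar\kappa)$, then $x=(\sigma^{nj}-1)(ax)$. By completeness,
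\begin{equation}\label{small}
\text{every element of $P_r$ is $h^{-1}\sigma^n(h)$ with $h\in P_r$.}
\end{equation}

An \emph{arc} in $P$ is a rational map $\gamma:\mathbb A^1\dashrightarrow G_{\LL}$ with $\gamma(0)=1$, for which there is $\phi\in\OO[t]$ such that $\phi\gamma$ is polynomial, $\phi(0)$ and $\phi(1)$ are units, and $\gamma(t)\in P$ whenever $t\in\OO$ and $\phi(t)$ is a unit. Let $P^\circ$ be the group generated by the end points $\gamma(1)$.

\begin{lemma}\label{lang}
If $P$ is $\sigma$-stable, every $g\in P^\circ$ is $h^{-1}\sigma(h)$ with $h\in P$.
\end{lemma}
\begin{proof}
Write $g$ using finitely many arcs. By interpolation, the coefficients of each $\phi\gamma$ lie in $\EE$. Modulo $p^r$, these and the coefficients of $\phi$ lie in a $\sigma$-stable $W(\bar\kappa)$-algebra of finite length. By Greenberg's construction, its unit group is the group of $\bar\kappa$-points of an algebraic $\kappa$-group. Evaluating the arcs and their conjugates at Teichm\"uller elements gives irreducible subvarieties through $1$. They generate a connected $\kappa$-subgroup which contains the image of $g$ and whose points come from $P$. By Lang's theorem there is $h\in P$ with $hg\sigma(h)^{-1}\in P_r$. Now use (\ref{small}).
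\end{proof}

Let $G$ be almost simple and simply connected. Let $\hat G$ be the central extension of $G(\LL)$ by $\Z$ obtained from $\tilde G(\LL)$ through $\omega$. A hat on a subgroup denotes its preimage, and $\hat u$ is the canonical lift of a unipotent element $u$.

\begin{lemma}\label{theta}
There is a unique homomorphism $\theta:\hat P\to\Q$ which is the identity on $\Z$ and kills a lift of $P_r$ for large $r$. These maps agree on intersections, are invariant under conjugation and $\sigma$, and kill the elements $\hat u$.
\end{lemma}
\begin{proof}
Take a section $s$ of $\tilde G$ on a Zariski neighbourhood of $1$, with $s(1)=1$. Its cocycle is a sum of symbols of units of the local ring of $G\times G$ at $1$. These units have constant valuation near $1$. So $s$ gives a homomorphism $P_r\to\hat G$ for large $r$. For the same reason $s(u)=\hat u$ near $1$ on any given unipotent subgroup. The lift of $P_r$ is unique, because $P_r$ is $\ell$-divisible for $\ell\ne p$. So $\hat P/s(P_r)$ is a central extension of a locally finite group by $\Z$. Such a group has a unique homomorphism to $\Q$ extending the identity of $\Z$. The other claims follow from uniqueness and from $u^{p^j}\to1$.
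\end{proof}

The next statement is analogous to Kato's results on two-dimensional local fields.

\begin{prop}\label{pi}
Index equals period over $L$, and $\LL$ is good. For $0\ne\alpha\in\Br(L)$ there is $c\in L^*$ with $\alpha\cup(c)\ne0$.
\end{prop}
\begin{proof}
Let $D$ be a division algebra of degree $d$ over $L$ which stays a division algebra over $L'$. We claim that some $[D]\cup(c)$ has order $d$.

Let $G=SL_3(D)$ and let $P$ be the group of integral matrices. By (\ref{cd2})(i) there are $d_1,d_2\in D_{\LL}^*$ whose reduced norms $c_1,c_2$ have values forming a basis of $\Gamma$. Put $z_1=\diag(d_1,d_1^{-1},1)$, $z_2=\diag(d_2,1,d_2^{-1})$ and $\hat g=[\hat z_1,\hat z_2]\in\hat P$, for any lifts. On diagonal matrices, $\theta([\hat z,\hat z'])$ is bimultiplicative and vanishes if $z\in P$. Now $z_1^d\equiv\diag(c_1,c_1^{-1},1)$ modulo $P$. For this matrix and $z_2$ the commutator of lifts is $\pm\omega\{c_1,c_2\}=\pm1$, by the formula for commutators of diagonal matrices over a splitting field. Hence $\theta(\hat g)=\pm1/d$.

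Choose $n$ with $g\sigma(g)\cdots\sigma^{n-1}(g)\in P_r$, and write this element as $h^{-1}\sigma^n(h)$ with $h\in P_r$. Then $b=hg\sigma(h)^{-1}$ satisfies $(b\sigma)^n=\sigma^n$, so $\sigma\mapsto b$ is a cocycle of $\Delta$ in $G(L')$. It has a lift $\hat b$ with $\theta(\hat b)=\pm1/d$. Thus $\hat b\sigma(\hat b)\cdots\sigma^{n-1}(\hat b)=\pm n/d\in\Z$, and the boundary of the cocycle is $\pm1/d\in\Q/\Z=H^2(\Delta,\Z)$. The claim follows from (\ref{delta}).

Applying the claim over all finite extensions of $L$ shows that index equals period over $L'$ and its finite extensions. So $\LL$ is good by (\ref{serre}). By (\ref{descent}) and induction on the period, index equals period over $L$.

If $\alpha_{L'}\ne0$, the claim gives an unramified $M/L$ and $m\in M^*$ with $\alpha\cup(m)\ne0$. Then $\alpha\cup(N_{M/L}m)\ne0$ by (\ref{h3}). If $\alpha_{L'}=0$, then $\alpha=\chi\cup(b)$ with $\chi$ unramified of order $n$ and $v(b)\notin n\Gamma$. In this case $\alpha\cup(c)=\pm\chi(\sigma)\,v(b)\wedge v(c)$ is non-zero for some $c$.
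\end{proof}

\section{The Rost invariant over fields of type 3}\label{s-rost}

Let $G$ be almost simple and simply connected over $L$, and isotropic over $\LL$. Since $\LL$ is complete, $G_{\LL}$ has a Bruhat--Tits building, on which $\sigma$ acts (\cite{BT}, \cite{MSV}, \cite{St2}). Let $S$ be a maximal $\LL$-split torus, with cocharacter lattice $Y$, centraliser $Z$ and apartment $\Ap$. Let $N$ be its normaliser in $G(\LL)$ and $U_a$ the root group of a non-divisible relative root $a$. For $1\ne u\in U_a(\LL)$, the element $m(u)=u'uu''\in N$, with $u',u''\in U_{-a}(\LL)$, acts on $\Ap$ as a reflection. We call its fixed hyperplane the \emph{wall} of $u$. The translations in $N$ form a group containing $Y\otimes\Gamma$ with finite index.

For $x\in\Ap$, let $G_x$ be the stabiliser and $U_{a,x}=U_a(\LL)\cap G_x$. The group generated by the $U_{a,x}$ is transitive on the apartments through $x$, and $G_x=\langle U_{a,x}\rangle N_x$ (\cite[\S7.4]{BT}). The group $G_x$ is open, hence bounded by (\ref{cd2})(iii) and \cite{Pra}. Conjugation by a cocharacter of $S$ positive on $a$ gives arcs, so $U_{a,x}\subset G_x^\circ$. A finitely generated group of isometries with a bounded orbit fixes a point of the building (\cite{St1}). This applies to $\sigma$, since a power of $\sigma$ fixes an apartment pointwise.

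\begin{lemma}\label{tori}
Every $\sigma$-fixed point $x$ lies in the apartment of a torus $S$ defined over $L$. If $w$ is a product of reflections in walls through $x$, there is another such torus on whose cocharacters Frobenius acts as $w\sigma$.
\end{lemma}
\begin{proof}
Take any $S$ whose apartment contains $x$. Then $\sigma(S)=g^{-1}Sg$ with $g\in G_x^\circ$. Write $g=h^{-1}\sigma(h)$ by (\ref{lang}). Then $hSh^{-1}$ is $\sigma$-stable. For the second claim, start from a $\sigma$-stable $S$ and take for $g$ a product of elements $m(u)$ representing $w$.
\end{proof}

Fix $S$ defined over $L$, and put $\hat m(u)=\hat u'\hat u\hat u''$. Until (\ref{rost}) we assume:

\smallskip
$(*)$ for some finite extension $E/\LL$ there is a homomorphism $R_{E/\LL}SL_2\to G_{\LL}$ which maps each geometric factor isomorphically onto the $SL_2$ of a long root.

\begin{lemma}\label{level}
The elements $\hat m(u)$ generate $\hat N$.
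\end{lemma}
\begin{proof}
Let $\hat G^+$ be generated by the lifts of the root groups. By (\ref{cd2})(iii), $\hat G=\hat G^+\Z$, so $\hat G^+$ contains $[\hat G,\hat G]$. Hence it contains the Steinberg symbols of $SL_2(E)$. Computing over a splitting field, the symbol of $a,b\in E^*$ is $\pm[E:\LL]\,v(a)\wedge v(b)$. These generate $\Z$, because $[v(E^*):\Gamma]=[E:\LL]$. So $\hat G=\hat G^+$, and the Bruhat decomposition gives the lemma (\cite[6.1.2]{BT}).
\end{proof}

Let $N^0\subset\hat N$ be generated by the elements $\hat m(u_1)\hat m(u_0)^{-1}$, where $u_0,u_1$ lie in the same root group and have the same wall. It is normal and $\sigma$-stable, and it acts trivially on $\Ap$. Put $\hat W=\hat N/N^0$.

\begin{lemma}\label{n0}
We have $N^0\cap\Z=0$. The image of $N^0$ lies in $G_x^\circ$ for all $x\in\Ap$.
\end{lemma}
\begin{proof}
Each generator is a product of lifts of unipotent elements fixing a point of its wall. So $\theta$ kills $N^0$, which gives the first claim.

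Choose $\lambda\in Y$ positive on $a$, and put $u_t=\Int(\lambda(t))u_1\cdot\Int(\lambda(1-t))u_0$. This is polynomial in $t$. For $t\in\OO$, the element $u_t$ fixes the common wall of $u_0$ and $u_1$. For $u\in U_a$, let $d(u)$ be the determinant of the component $\mathrm{Lie}\,U_{-a}\to\mathrm{Lie}\,U_a$ of $\mathrm{Ad}(u)$. The map $m$ is regular on $\{d\ne0\}$, and $d(u)=d(m(u))$. So $v(d(u))$ is a strictly increasing function of the half-apartment fixed by $u$. Thus $\phi(t)=d(u_t)/d(u_0)$ lies in $\OO[t]$, and $\phi(t)$ is a unit exactly when $u_t$ has the same wall as $u_0$. Hence $m(u_t)m(u_0)^{-1}$ is an arc in $G_x$, with denominator a power of $\phi$.
\end{proof}

We have $\hat m(u^{-1})=\hat m(u)^{-1}$ and $\hat m(u')=\hat m(u)$. So $\hat W$ is generated by involutions $s_\Pi$, one for each wall $\Pi$, and
\begin{equation}\label{conj}
ws_\Pi w^{-1}=s_{w\Pi}\qquad\text{for }w\in\hat W\rtimes\langle\sigma\rangle.
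\end{equation}

Take as origin of $\Ap$ an intersection of walls in the directions of the simple roots. The subset $Y\otimes\Gamma\otimes\Q$ of $\Ap$ is stable under $N$ and $\sigma$. A basis of $\Gamma$ splits it as $\Ap_1\times\Ap_2$, with $\Ap_i\simeq Y\otimes\Q$, and $N$ and $\sigma$ act on each factor. Each wall is a product $\Pi_1\times\Pi_2$. The image $W_1$ of $\hat W$ on $\Ap_1$ is an irreducible affine Weyl group. Fix an alcove of $W_1$ and let $I$ be its set of walls, so $|I|=\dim S+1$.

For $i\in I$, the walls with first component $i$ form a discrete set of parallel hyperplanes in $\Ap_2$, stable under its own reflections. So they form an arithmetic progression $(\Pi_{i,k})_{k\in\Z}$, which we orient by the inward direction of $i$. By (\ref{conj}), the element $t_i=s_{\Pi_{i,k+1}}s_{\Pi_{i,k}}$ does not depend on $k$. Put $s_i=s_{\Pi_{i,0}}$.

\begin{lemma}\label{basis}
The kernel $Q$ of $\hat W\to W_1$ is the free abelian group $\Z^I$ on the $t_i$.
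\end{lemma}
\begin{proof}
An element $t\in Q$ shifts each progression. By (\ref{conj}) it commutes with $t_i$, and $ts_it^{-1}s_i\in\langle t_i\rangle$. So $Q'=\langle t_i:i\in I\rangle$ is abelian and normalised by the $s_i$. Any wall is carried to some $\Pi_{i,k}$ by a product of the $s_j$, so $\hat W=Q'\langle s_i\rangle$. The $s_i$ satisfy the Coxeter relations of $W_1$, because the braid relation for two non-parallel walls is an instance of (\ref{conj}). Hence $Q=Q'$. Finally $Q$ contains the central $\Z$, and it acts on $\Ap_2$ through a lattice of rank $\dim S$. So its rank is at least $|I|$.
\end{proof}

For $J\subsetneq I$ put $\hat W_J=\langle s_j,t_j:j\in J\rangle$. It is generated by the $s_\Pi$ with $\Pi_1$ containing the face of the alcove cut out by $J$. As above, $\hat W_J\cap Q=\Z^J$. So $\hat W_J$ acts faithfully on $\Ap_2$ as an affine Weyl group.

Choose $n$ such that $\sigma^n$ acts trivially on $\hat W$ and $\Ap$, and work in $\hat W\rtimes\langle\sigma\rangle/\langle\sigma^n\rangle$. On the coset $\hat W\sigma$, let $\sim$ be the equivalence relation generated by $\hat W$-conjugation and by $\gamma\sim s_\Pi\gamma$ whenever $\gamma$ fixes a point of $\Pi$.

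\begin{prop}\label{moves}
Any two elements $\gamma,\gamma'\in\hat W\sigma$ of finite order are equivalent.
\end{prop}
\begin{proof}
After conjugation, $\gamma$ fixes a point $x_1$ of the closed alcove. Let $J$ be the set of walls of the alcove through $x_1$. Then $\gamma\in\hat W_J\rho$, where $\rho$ stabilises the alcove and fixes $x_1$. Define $J'$ and $\rho'$ in the same way for $\gamma'$. We have $\rho'=t\rho$ with $t\in\Z^I$. Both $\rho$ and $\rho'$ act on $\Z^I$ by the same permutation $\varpi$ of $I$, which preserves $J$ and $J'$.

All elements of finite order in $\hat W_J\rho$ are equivalent. Indeed, such an element fixes a point $(x_1,x_2)$. Multiplying by reflections in walls through this point, we make it stabilise an alcove of $\hat W_J$ in $\Ap_2$. The coset has exactly one element stabilising a given alcove, and these elements are conjugate under $\hat W_J$. The same holds for $\hat W_{J'}\rho'$.

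Let $e$ be a multiple of $n$ and of the orders of $\gamma$ and $\gamma'$. Then $\rho^e\in\Z^J$, $\rho'^e\in\Z^{J'}$ and $\rho'^e=\rho^e+\sum_{k<e}\varpi^kt$. So the component of $t$ outside $J\cup J'$ has norm zero and lies in the image of $1-\varpi$. Conjugating $\gamma'$ by an element of $Q$, we may assume this component is zero.

Let $t_J$ be the component of $t$ in $\Z^J$, and put $\rho''=t_J\rho$. Then $\rho''\in\hat W_J\rho\cap\hat W_{J'}\rho'$ and $\rho''^e\in\Z^{J\cap J'}$. Choose $\gamma''\in\hat W_{J\cap J'}\rho''$ stabilising an alcove of $\hat W_{J\cap J'}$. Then $\gamma''^e$ lies in $\hat W_{J\cap J'}$ and stabilises an alcove, so it is trivial. Hence $\gamma\sim\gamma''\sim\gamma'$.
\end{proof}

\begin{theorem}\label{rost}
For every almost simple simply connected group $G$ over $L$, the Rost invariant $H^1(L,G)\to H^3(L)$ is injective.
\end{theorem}
\begin{proof}
It suffices to show that the kernel is trivial. We first reduce to $(*)$.

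In type $A$, replace $SL_1(B)$ by $SL_2(B)$, and $SU(h)$ by $SU(h\perp h\perp-h\perp-h)$. These inclusions preserve $r$ and have trivial kernel on $H^1$. In the unitary case this follows from Witt cancellation and from the fact that the image of $\Nrd$ on $U(h)(L)$ depends only on the underlying Brauer class (\cite[p.~202]{KMRT}). Over $\LL$ the new groups contain a Weil restriction of some $SL_2(D)$, and a maximal subfield of $D$ gives $(*)$.

In type $C_n$, $n\ge2$, the parabolic subgroup of the second node exists over $\LL$ by (\ref{cd2})(iv). So $G_{\LL}$ contains the spin group of an isotropic $5$-dimensional form, and an isotropic $4$-dimensional subform gives $(*)$. In the other types the highest root is a fundamental weight, with trivial Tits algebra. Its parabolic subgroup exists over $\LL$, which gives $(*)$ with $E=\LL$.

Let $r(\xi)=0$. By (\ref{serre}), $\xi$ is given by a cocycle $z$ of $\Delta$ in $G(L')$. By (\ref{tori}) applied to the twisted group, we may assume that $z$ takes values in $N$. By (\ref{delta}) it lifts to a cocycle in $\hat N$.

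Let $\mathscr S\subset\hat W\sigma$ be the set of classes $\hat b\sigma$, with $\hat b\in\hat N$, such that $b=h^{-1}z_\sigma\sigma(h)$ for some $h\in G(\LL)$. It contains an element of finite order and is stable under conjugation. Suppose that $\hat b\sigma\in\mathscr S$ fixes a point $x$ on the wall of $u$. Now $\Int(b)\sigma$ is the Frobenius of an $L$-form of $G_{\LL}$. By (\ref{lang}) for this form, $m(u)b=h^{-1}b\sigma(h)$ with $h\in G_x$. So $\mathscr S$ is stable under $\sim$, and $\sigma\in\mathscr S$ by (\ref{moves}).

Thus we may take $b$ in the image of $N^0$. By (\ref{n0}) and (\ref{lang}), $z_\sigma=h^{-1}\sigma(h)$ for some $h\in G(\LL)$. So the torsor has a $\sigma$-fixed $\LL$-point, that is, an $L$-point.
\end{proof}

\section{Norms from splitting fields}\label{s-norm}

In this section we produce $R$-trivial elements of reductive groups over $L$ by means of (\ref{np}).

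\begin{lemma}\label{norms}
Let $E$ be an \'etale $L$-algebra, $\beta\in\Br(E)$ and $c\in L^*$ with $\beta\cup(c)=0$. Assume one of the following:

(i) $E$ is split;

(ii) $[E:L]\le3$ and $\cores\beta=0$;

(iii) $E$ is the product of $L$ and a cubic field, $2\beta=0$ and $\cores\beta=0$.

\noindent Then $c$ is a product of norms from finite extensions $M/L$ with $\beta_{E\otimes M}=0$.
\end{lemma}
\begin{proof}
We repeat the following step. Let $\gamma\in\Br(L)$ have prime order $\ell$, with $\gamma\cup(c)=0$. By (\ref{pi}) and (\ref{rost}), $c$ is a reduced norm from an algebra of degree $\ell$. So $c=N_{M/L}(m)$, where $M$ has degree $\ell$ and splits $\gamma$. If $M$ is linearly disjoint from the factors of $E$, then $\beta\cup(m)=0$ by (\ref{h3}), and we may replace $(L,c)$ by $(M,m)$.

This proves (i), by induction on the order of the group generated by the components of $\beta$. Applied to the component of $\beta$ on $L$, it reduces (iii) to (ii).

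In (ii) we may treat one prime $\ell$ at a time, after an extension of degree prime to $\ell$. Then $\beta$ is $\ell$-primary, and $E$ is split or equal to $L_1$ or $L\times L_1$, with $L_1/L$ cyclic of degree $\ell$. Let $\chi$ be a character defining $L_1$. It suffices to prove the conclusion for $E=L_1$, with no condition on $\beta_0=\cores\beta$. The hypothesis on $c$ reads $\beta_0\cup(c)=0$.

The group $L^*/N(L_1^*)$ is not cyclic. If $L_1/L$ is unramified, it maps onto $\Gamma/\ell\Gamma$. Otherwise it maps onto a quotient of $\Gamma$ of order $\ell$. If it were cyclic with generator $a$, all units would be norms, so $\chi\cup(a)\cup(a)=\chi\cup(a)\cup(-1)=0$. Then $\chi\cup(a)\ne0$ would be orthogonal to $L^*$, contradicting (\ref{pi}).

The group $\{c:\beta_0\cup(c)=0\}$ has cyclic quotient in $L^*$, so it is generated by elements outside $N(L_1^*)$. We may thus assume $c\notin N(L_1^*)$, and then the step always gives $M\ne L_1$. Let $B$ be the group generated by the conjugates of $\beta$. We induct on $|B|$ plus the order of $\beta_0$. If $\beta_0\ne0$, take for $\gamma$ a multiple of $\beta_0$ of order $\ell$. If $\beta_0=0$ and $B\ne0$, take an invariant element of $B$ of order $\ell$. It equals $\gamma_{L_1}$ for some $\gamma\in\Br(L)$, and $\ell\gamma=\cores\gamma_{L_1}=0$. By (\ref{pi}) there is $b$ with $\chi\cup(b)\cup(c)\ne0$. Adding a multiple of $\chi\cup(b)$ to $\gamma$, we get $\gamma\cup(c)=0$. The step then lowers $|B|$.
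\end{proof}

\begin{lemma}\label{lift}
Let $f:H\to C$, $M/L$ and $e$ be as in \S\ref{s-pre}. If $m\in M^*$ is a product of norms from extensions of $M$ killing $\beta(e)$, then $N_{M/L}e(m)\in f(RH(L))$.
\end{lemma}
\begin{proof}
By (\ref{np}) we may assume $M=L$ and $\beta(e)=0$. We may also assume that $v(m)$ is primitive in $\Gamma$, since such elements generate $L^*$. Let $X$ be the flag variety of $H'$ given by the minuscule coweights attached to $e$. Over any field where $X$ has a point, $e$ lifts to a central cocharacter of a Levi subgroup of $H$.

Consider the tower $L_j=L(\sqrt[j!]{-m})$. The element $m$ is a norm from each $L_j$. The union is a good field by (\ref{h3}), (\ref{pi}) and (\ref{rost}). So $X(L_j)\ne\emptyset$ for some $j$ by (\ref{cd2})(iv), and (\ref{np}) applies.
\end{proof}

We count trialitarian groups among the exceptional ones. Let $G$ be almost simple and simply connected over $L$. Let $\mathscr D$ be its Dynkin diagram or, if $G$ is exceptional, possibly its extended diagram. A proper connected reductive $L$-subgroup $H_1$ of maximal rank is \emph{admissible} if its root system has a basis $\mathscr D\setminus O$, the $*$-action of $H_1$ on characters preserves $\mathscr D$, and $O$ is a single orbit. For the extended diagram of $D_4$ we also require that the orbits on the four ends have sizes $1$ and $3$. Levi subgroups of maximal parabolic $L$-subgroups are admissible.

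\begin{prop}\label{adm}
If $H_1$ is admissible and $H_1^{sc}(L)/R=1$, then $H_1(L)/R=1$.
\end{prop}
\begin{proof}
The coroots $-\alpha_o^\vee$, $o\in O$, give an equivariant surjection $\Z^O\to\pi_1(H_1)$. Its kernel is $0$ or the trivial module $\Z$. So $H_1$ has a central extension $H$ by $1$ or $\Gm$ with $\pi_1(H)=\Z^O$, and it suffices to treat $H$. We have $H'=H_1^{sc}$ and $C=R_{M/L}\Gm$, where $M$ is the field of definition of a node $o\in O$. Let $e$ be the corresponding cocharacter, and let $m\in M^*=C(L)$ lie in $f(H(L))$. We must show that $m\in f(RH(L))$.

The components of $\mathscr D\setminus O$ adjacent to $o$ define an \'etale $M$-algebra $E$, and $\beta(e)$ is supported on $E$. Since $\mathscr D$ is a tree, the adjacent pairs (node of $O$, component) with the component in a given orbit form a single orbit. So (\ref{centre}) and the injectivity of corestriction give $\beta(e)\cup(m)=0$.

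Suppose $E$ is not split. Then $G$ is simply laced. The irreducible $H'$-module with lowest weight $\alpha_o$ is realised in $\mathrm{Lie}(G)$ over $M$, so its Tits algebra vanishes. This gives $\cores_{E/M}\beta(e)=0$. Moreover $[E:M]\le3$, unless $o$ is the centre of the extended diagram of $D_4$, where we are in case (iii) of (\ref{norms}). So in all cases (\ref{norms}) and (\ref{lift}) apply.
\end{proof}

\section{$R$-equivalence over fields of type 3}\label{s-R}

In this section we show that $G(L)/R=1$, first for simply connected groups and then for their quotients.

\begin{prop}\label{classical}
If $G$ is almost simple, simply connected and classical, then $G(L)/R=1$.
\end{prop}
\begin{proof}
\emph{Type $^1\!A$.} Here $G(L)/R=SK_1(D)$ by Voskresenskii's theorem, and we follow Wang's induction. We may assume that $D$ is a division algebra of degree $d$, a power of a prime $\ell$. Let $\Nrd(x)=1$. After an extension of degree prime to $\ell$, the element $x$ lies in the centraliser $D_1$ of a cyclic subfield $M$ of degree $\ell$. Write $\Nrd_{D_1}(x)=\rho(b)/b$, with $\rho$ generating $\Gal(M/L)$. By (\ref{pi}) and (\ref{h3}), the classes $[D_1]\cup(c)$ with $c\in L^*$ fill the $(d/\ell)$-torsion of $H^3(M)$. Scaling $b$, we may assume $[D_1]\cup(b)=0$, so $b=\Nrd_{D_1}(y)$ by (\ref{rost}). If $g\in D^*$ induces $\rho$, then $x[g,y]^{-1}\in SL_1(D_1)$, and we conclude by induction.

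\emph{Type $^2\!A$.} The group $SU(B,\tau)(L)/R$ depends only on the Brauer class of $B$ (\cite{CM}). So we may take for $G$ the group of a hyperbolic plane over $B$. Then $G(L)$ is generated by unipotent elements and a Levi subgroup whose derived group is a Weil restriction of $SL_1(B)$. Apply (\ref{adm}).

\emph{Type $C$.} The group is rational.

\emph{Types $B$ and $D$.} By (\ref{pi}), $G=\Spin(V)$, where $V$ is a quadratic space over $Q=L$ or a skew-hermitian space over a quaternion division algebra $Q$. Subspaces are taken non-degenerate, and the degree of a subspace is that of its endomorphism algebra. We may assume $\deg V\ge7$. Let $Cl(V)$ be the special Clifford group. It is rational, and $\Spin(V)$ is the kernel of its spinor norm. Let $Sn(V)\subset L^*$ be the image of $Cl(V)(L)$. The group $\mathscr K=Cl(V)(L)/RG(L)$ is abelian. By the Cartan--Dieudonn\'e theorem it is generated by the groups $Cl(V_2)(L)$, for subspaces $V_2$ of degree $2$. The group $Sn(V_2)$ is the norm group of the discriminant extension of $V_2$, which splits $Q$.

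There is a subspace $V_4$ of degree $4$ with $Sn(V_4)\supset Sn(V_2)$ for all $V_2$. Suppose first that some $V_4$ has non-trivial discriminant. Its Clifford algebra $B$ is a quaternion algebra over a quadratic field, with $\cores[B]=[Q]$ and $Sn(V_4)=L^*\cap\Nrd(B^*)$ (\cite[\S15]{KMRT}). By (\ref{h3}) and (\ref{rost}), this group is $\Nrd(Q^*)$, which contains every $Sn(V_2)$. Otherwise any two orthogonal $V_2$ have the same discriminant. Since $\deg V\ge7$, all $V_2$ then do, and any $V_4$ works.

After conjugating a given $V_2$, the sum $V_2+V_4$ is non-degenerate of degree $6$. Its spin group has type $A_3$. So elements of $Cl(V_2)(L)$ and $Cl(V_4)(L)$ with the same spinor norm agree in $\mathscr K$. Hence $Cl(V_4)(L)\to\mathscr K$ is onto, and $G(L)=RG(L)\Spin(V_4)(L)=RG(L)$.
\end{proof}

\begin{theorem}\label{Rsc}
If $G$ is semisimple and simply connected over $L$, then $G(L)/R=1$.
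\end{theorem}
\begin{proof}
We induct on $\dim G$, for all $L$ at once. We may assume that $G$ is almost simple and exceptional. If $G$ is isotropic, apply (\ref{adm}) to a Levi subgroup. So let $G$ be anisotropic. By (\ref{cd2})(iv), the index of $G_{\LL}$ is read off from its Tits algebras. Either $G_{\LL}$ is split, or its relative root system is $F_4$, $G_2$ or $BC_1$. (If a trialitarian group becomes inner over $\LL$, its three Tits algebras are conjugate.)

Let $g\in G(L)$. The group $G(L)$ is bounded (\cite{Pra}), so $g$ and $\sigma$ fix a common point $x$. Choose $S$ through $x$ as in (\ref{tori}). As $S$ is anisotropic over $L$, the point $x$ is the only $\sigma$-fixed point of $\Ap$. Let $S_{ad}$ be the image of $S$ in $G_{ad}$, with cocharacter lattice $Y_{ad}$. In the non-split cases $Y=Y_{ad}$, as the coroots span the coweight lattice.

No wall passes through $x$. Otherwise we could choose $w$ in (\ref{tori}) so that $w\sigma$ preserves a chamber of the reflection group at $x$. Then $w\sigma$ would fix a non-zero vector, and $G$ would be isotropic.

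\emph{Step 1. Every $n\in N\cap G(L)$ is fixed by a non-trivial $L$-homomorphism $\nu:\mu_m\to S_{ad}$, acting by conjugation.}
We regard $\nu$ as a $\sigma$-invariant element of $Y_{ad}\otimes\Q/\Z$. For $BC_1$, take $\mu_2\subset S$. In the other cases let $\Lambda$ be the lattice of translations preserving the set of walls. Both $n$ and $\sigma$ fix $x$ and move the origin by elements of $\Lambda$. In the split case this is because the special points form $\Lambda=Y_{ad}\otimes\Gamma$. For $F_4$ and $G_2$ it is because the linear parts lie in the Weyl group. Since $x$ lies on no wall, it defines a non-zero element of $\Lambda\otimes\Q/\Z$ fixed by $n$ and $\sigma$.

In the split case take for $\nu$ a non-zero coordinate of this element. As $n$ moves the origin by an element of $Y\otimes\Gamma$, it also fixes the lift of $\nu$ to $Y\otimes\Q/\Z$ given by $x$, as required. For $F_4$ and $G_2$, some $\Lambda/\ell\Lambda$ has a non-zero fixed vector. By the Brauer--Nesbitt theorem, $Y/\ell Y$ has a trivial composition factor. Since $n$ and $\sigma$ commute, it has a non-zero fixed vector $\nu$.

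\emph{Step 2. $N\cap G(L)\subset RG(L)$.}
By Steinberg's theorem, $H_1=G^\nu$ is connected reductive. By (\ref{adm}) and induction it suffices to show that it is admissible. Take a maximal $L$-torus of $H_1$ containing $S$. Lift $\nu$ to a rational coweight $y$, and choose an alcove of the absolute affine root system with $y$ in its closure. Correct each Galois automorphism by a coweight translation so that it fixes $y$, and then by the Weyl group of $H_1$ so that it fixes the alcove. This gives an action on the extended diagram $\mathscr D$ which is the $*$-action of $H_1$. The walls through $y$ give a basis of the roots of $H_1$. The other nodes form one orbit, because the centre of $H_1$ is anisotropic.

In type $D_4$ this action induces triality. It is cyclic in the split case. Otherwise $\nu\in Y\otimes\Q/\Z$, so the translations are by coroots and one end is fixed. In both cases the orbits on the ends have sizes $1$ and $3$.

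\emph{Step 3. A finite group of $R$-trivial automorphisms.}
Let $\Sigma\simeq S_{ad}(\kappa)$ be the prime-to-$p$ torsion of $S_{ad}(L)$. Its elements are norms from an unramified splitting field, so they are $R$-trivial. We claim that no relative root $a$ is trivial on $\Sigma$. Otherwise $a=q\sigma\chi-\chi$ with $\chi$ in the root lattice, up to replacing $\sigma$ by its inverse. Then
$$|a|^2=(q-1)^2|\chi|^2+q|\sigma\chi-\chi|^2.$$
As $\sigma\chi\ne\chi$, this is at least $3$ times the squared length of a short root. For $BC_1$, where $\sigma=-1$, the factor is at least $9$. So the root system is $G_2$, $q=2$, and $\sigma$ is a rotation of order $6$. Then $1-\sigma$ is invertible on $Y_{ad}$, contradicting Step 1 for $n=1$. Hence the connected centraliser of $\Sigma$ in $G$ is $Z$.

\emph{Step 4. $g\in RG(L)$.}
Use the notation of \S\ref{s-lang} for $G_{ad}$, with $P$ generated by $S_{ad}(\OO)$ and the image of $G_x$. Let $u\in U_{a,x}$. Since $x$ is on no wall and $\Gamma$ is dense, $u=su_1s^{-1}$ with $u_1\in U_{a,x}$, $s\in S(\LL)$ and $v(a(s))>0$. The weight components of $u_1-1$ lie in $\EE$, so $u\equiv1$ modulo $\EE^+$. Thus $g\equiv n_1$ modulo $\EE^+$ for some $n_1\in N_x$.

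For $s\in\Sigma$, the element $n_1sn_1^{-1}\in S_{ad}(\OO)$ is congruent to its $\sigma$-conjugate. Both have order prime to $p$, so they are equal and lie in $\Sigma$. Hence $g\Sigma g^{-1}\subset\Sigma B$, where $B=\{y\in G_{ad}(L):\|y-1\|\le\varepsilon\}$ for some $\varepsilon<1$. The group $B$ is complete for a filtration whose quotients are abelian $p$-groups. By coprime action, $g\Sigma g^{-1}=b\Sigma b^{-1}$ with $b\in B$, and $B$ is the product of the closure of $[B,\Sigma]$ and the centraliser $B^\Sigma$. This closure lies in the image of $RG(L)$, which is open. So after multiplying $g$ by an element of $RG(L)$, it normalises $\Sigma$. It then normalises $Z$ and $S$, and Step 2 applies.
\end{proof}

The critical types first appear in the next proof.

\begin{theorem}\label{Rall}
Let $G$ be almost simple over $L$. If $G$ is critical, assume that $D_G=0$ or that $A_G$ has odd order. Then $G(L)/R=1$.
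\end{theorem}
\begin{proof}
Let $\mathscr N\subset H^1(L,\mu)$ be generated by the classes $\cores_{M/L}\lambda_*(m)$ with $\beta_\lambda\cup(m)=0$. We claim that $\ker\psi\subset\mathscr N$. We may treat the $\ell$-primary part $\pi$ of $\pi_1(G)$ for one prime $\ell$, after an extension of degree prime to $\ell$. Let $\psi(x)=0$. There are four cases, and we use (\ref{centre}) and (\ref{h3}) in each.

(a) $\pi$ is cyclic with trivial action. Then $x=\lambda_*(c)$ with $\beta_\lambda\cup(c)=0$.

(b) $\pi=(\Z/2)^2$ is induced from a quadratic extension. Then $x=\cores\lambda_*(z)$ with $\beta_\lambda\cup(z)=0$.

(c) $\pi=(\Z/2)^2$ with trivial action. Then $x=\lambda_{1*}(c_1)+\lambda_{2*}(c_2)$ with $\beta_{\lambda_1}\cup(c_1)=\beta_{\lambda_2}\cup(c_2)$. If this value is $0$, we are done. If it is $\frac12$, there is $c$ with $\beta_{\lambda_1}\cup(c)=\beta_{\lambda_2}\cup(c)=\frac12$, since $L^*$ is not a union of two proper subgroups. Then
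$$x=\lambda_{1*}(c_1/c)+\lambda_{2*}(c_2/c)+(\lambda_1+\lambda_2)_*(c)\in\mathscr N.$$

(d) $\ell=2$ and $G$ is critical. By (\ref{gen}), $x=\cores\lambda_*(z)+\lambda_{0*}(c)$. One of $\beta_\lambda,\beta_{\lambda_0}$ is zero by hypothesis, so both terms lie in $\mathscr N$.

Now take $H$ as in (\ref{res}) and $h\in H(L)$. The class of $f(h)$ lies in $\ker\psi$. By the claim, (\ref{norms})(i) and (\ref{lift}), we have $h\in RH(L)\,T(L)\,G^{sc}(L)$. The last two groups consist of $R$-trivial elements, by the choice of $T$ and (\ref{Rsc}).
\end{proof}

\section{Local-global principle: patching setup}\label{s-patch}

We return to the function field $F$, and use the patching fields $F_P$, $F_U$, $F_\wp$ of \cite{HHK}.

\begin{theorem}\label{patch}
Let $G$ be a connected reductive $F$-group with $G(L)/R=1$ for all completions $L$ of type $3$. Let $X$ be a $G$-torsor with points over all $F_v$, $v\in\Omega_F$, and over all completions of types $3$ and $4$. Then $X(F)\ne\emptyset$.
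\end{theorem}
\begin{proof}
By \cite[Theorem 3.1]{HHKP} and \cite[Proposition 5.8]{HHK}, there are a regular model whose special fibre has strict normal crossings, a patching datum on it, and points $x_P\in X(F_P)$, $x_U\in X(F_U)$. For a branch $\wp$ at $P$ along $U$, write $x_U=x_Pg_\wp$. The torsor is determined by the double coset of $(g_\wp)$ in
$$\textstyle\prod G(F_P)\backslash\prod G(F_\wp)/\prod G(F_U)$$
(\cite[Corollary 3.6]{HHK}). The trivial double coset contains a neighbourhood of $1$. This is \cite[Proposition 3.7(1)]{GP}, applied to a Weil restriction to $\mathbb P^1$ as in \cite[\S4]{GP}. By twisting, every double coset is open.

Fix $\wp$, lying on a component $\eta$. Blow up $P$, then the point of the strict transform of $\eta$ above $P$, and so on. The union of the fields $F_Q$ of these points is a dense henselian subfield of $F_\wp$. So, moving within the double coset, we may assume $g_\wp\in G(F_Q)$ for one of these nodes $Q\ne P$.

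Let $w$ be a monomial valuation at $Q$ with rationally independent weights. Its completion $L$ is of type $3$. Under repeated blowing up, its centres $Q'$ are nodes, and the union of the fields $F_{Q'}$ is a dense henselian subfield of $L$. In characteristic $0$, a variety over such a subfield has a rational point if it has an $L$-point. Since $g_\wp\in RG(L)$, for some $Q'$ there is $\gamma\in G(F_{Q'}(t))$ with $\gamma(0)=1$ and $\gamma(1)=g_\wp$.

Do this for every $\wp$, and refine the patching datum on the new model (cf.\ \cite{HHK2}). Above $Q$ lies a chain of curves which starts on $\eta$ and passes through $Q'$. Choose local points as follows:
\begin{itemize}
\item $x_U$ on the old sets $U$;
\item $x_Pg_\wp$ on the patches of the chain before $Q'$;
\item $x_P\gamma(a)$ at $Q'$, where $a\in F_{Q'}$;
\item $x_P$ on the remaining patches above $P$.
\end{itemize}
Take $a$ close to $1$ at the branch of $Q'$ on the side of $\eta$, and close to $0$ at the other branch. The transition elements at these two branches are then as close to $1$ as we wish, and all the others equal $1$. Hence $X$ is trivial.
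\end{proof}

\section{Local-global principle: discrete valuations}\label{s-dvr}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\xi\in H^1(F,G)$ be trivial over all $F_v$. Take $H$ as in (\ref{res}). The boundary of $\xi$ in $H^2(F,T)$ vanishes, by (\ref{kato}) for the finite extensions of $F$. Since $H^1(F,C)=0$, the class $\xi$ comes from some $\eta\in H^1(F,G^{sc})$. We have $\eta\in\partial C(F_v)$ for all $v\in\Omega_F$. By (\ref{Rall}) and (\ref{patch}), it suffices to show that $\xi$ is trivial over each completion $L$ of type $3$ or $4$. In type $4$ this follows from (\ref{serre}).

Let $L$ be of type $3$. The group $r\partial C(L)\subset\Q/\Z$ is finite, say of order $n$. Write $C=R_{E/F}\Gm$ with $E$ \'etale. By (\ref{centre}) there is $\beta\in\Br(E)$ such that $r\partial(c)=\cores(\beta\cup(c))$ over every extension of $F$. By (\ref{h3}) and (\ref{pi}), $n\beta$ vanishes over $E\otimes L$. So it vanishes over $E\otimes F_1$ for some finite extension $F_1$ of $F$ inside $L$, as the henselization of $F$ has the same Galois theory as $L$. Hence $n\,r(\eta)$ vanishes over every divisorial completion of $F_1$. By (\ref{kato}) it vanishes over $F_1$, and so over $L$. Thus $r(\eta_L)\in r\partial C(L)$. By (\ref{rost}), $\eta_L\in\partial C(L)$, and $\xi_L$ is trivial.
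\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The groups in (i) and (ii) are products of Weil restrictions of non-critical almost simple groups, so Shapiro's lemma applies. In (iii), let $\varphi,\varphi'$ be the forms. We may assume $\dim\varphi\ge3$. As the discriminants agree, the class of $\varphi'$ in $H^1(F,PGO(\varphi))$ comes from the identity component $G$. This lift is locally trivial, because every component of $PGO(\varphi)$ has a rational point. The group $G$ is adjoint, and $D_G=0$ if it is critical. So the lift is trivial.
\end{proof}

\section{Failure of the principle for the critical types}\label{s-ex}

In this section we prove Theorem \ref{sharp}. Of the earlier sections, only \S\ref{s-pre} is used.

Let $4\mid d\mid n$, and let $m$ be twice the largest power of $2$ dividing $n/d$. Then $n/m$ is even. Let $K$ be a $p$-adic field with parameter $\pi$. Let $K'$ be its unramified quadratic extension, with character $\chi$. Assume that $K'$ contains a primitive $m$-th root of unity $\rho$ of norm $1$. This holds for every $K$ if $m=2$, in particular if $d=n$. In general it holds for $K=\Q_p$ with $p\equiv-1\pmod m$.

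Put $F=K(t)$ and $F'=K'(t)$. Let $D$ be the cyclic $F'$-algebra with generators $i,j$ and relations $i^m=t$, $j^m=\pi$, $ji=\rho ij$. As in \cite{PS}, it has an $F'/F$-involution $\tau$ fixing $i$ and $j$. The symmetric elements $a_1=1-\pi i$ and $a_2=1-\pi^{-1}i$ have reduced norms
$$f_1=1-\pi^mt,\qquad f_2=1-\pi^{-m}t.$$
Let $h$ be the hermitian form of rank $n/m$ which is the sum of $\langle a_1,-a_2\rangle$ and a hyperbolic form. Let $G=SU(h)/\mu$, with $\mu$ central of order $d$. By \cite[10.36]{KMRT},
$$A_G=(t,\pi)_{F'},\qquad D_G=\chi\cup(f_1f_2),$$
where $(t,\pi)$ is the quaternion algebra. Let $\eta\in H^1(F,SU(h))$ be the image of $(\pi)\in H^1(F,\mu_2)$ under $\mu_2\subset SU(\langle a_1\rangle)\subset SU(h)$. Let $\xi$ be its image in $H^1(F,G)$.

\begin{lemma}\label{loc}
The class $\xi$ is trivial over $F_v$ for every $v\in\Omega_F$.
\end{lemma}
\begin{proof}
The field $F_v$ is henselian for a valuation $w$ of rank $1$ or $2$ with $w(\pi)>0$. Suppose $w(t)\ge0$. Then $a_1$ is a principal unit of $F_v[i]$, hence a norm from the unramified extension $F_v[i]\otimes K'$. So $\langle a_1\rangle\simeq\langle1\rangle$.

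Suppose $w(t)<0$. Then $-a_2=\pi^{-1}i(1-\pi i^{-1})$, so $\langle-a_2\rangle\simeq\langle\pi^{-1}i\rangle$ in the same way. In this case multiply $\eta$ by the central class $(\pi)$, which does not change $\xi$. The group $\mu_2$ now acts by $-1$ on $\langle-a_2\rangle$ and on the hyperbolic part. On the latter it lies in a split torus, so that part contributes nothing.

In both cases $\xi$ comes from $(\pi)$ under $\mu_2\subset SU(\langle b\rangle)\subset SU(h)$, with $b=1$ or $b=i$. Choose $z\in K'$ of norm $1$ or $-1$ respectively, and put $y=zj^{m/2}$. Then $\tau(y)by=\pi b$. So $y/\sqrt\pi$ is a geometric point of $U(\langle b\rangle)$ whose coboundary is the class $(\pi)$. Its reduced norm is $u^{m/2}$, where $u=-z^2$ has norm $1$. Thus our class is the boundary of $u^{m/2}$ for the sequence
$$1\to SU(h)\to U(h)\to R^1_{F'/F}\Gm\to1.$$
Now $u^m$ is the reduced norm of $u\in U(\langle b\rangle)(F_v)$, and $n/d$ is an odd multiple of $m/2$. So the class is also the boundary of $u^{n/d}$. This element lifts to a central $d$-th root of $u$. Hence the class comes from $H^1(F_v,\mu)$.
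\end{proof}

\begin{lemma}\label{glob}
The class $\xi$ is not trivial over $F$.
\end{lemma}
\begin{proof}
Let $D_0$ be the discriminant algebra of $(D,\tau)$. It is unramified on $\mathbb P^1_K$ outside $0$ and $\infty$. By (\ref{centre}) for $SU(\langle a_1\rangle)$,
$$r(\eta)=\bigl(D_0+\chi\cup(f_1)\bigr)\cup(\pi).$$
If $\xi$ were trivial, then (\ref{gen}) and (\ref{centre}) would give $z\in F'^*$ and $c\in F^*$ with
$$r(\eta)=\cores\bigl(A_G\cup(z)\bigr)+D_G\cup(c).$$
For a closed point $x$ of $\mathbb P^1_K$, let $\inv_x:H^3(F)\to\Br(K(x))=\Q/\Z$ be the residue. By the reciprocity law, $\sum_x\inv_x=0$.

At $x=0$ and $x=\infty$, the function $f_1f_2$ is a square in $F_x$, so $\inv_x(D_G\cup(c))=0$. At every other point we claim that
$$\inv_x\bigl(D_G\cup(c)\bigr)=\inv_x\bigl(\chi\cup(f_1)\cup(\pi)\bigr).$$
If $K'\subset K(x)$, both sides vanish. Otherwise $K'K(x)$ is a quadratic extension of the local field $K(x)$, so it splits the specialisation of $(t,\pi)$. Then $A_G$ vanishes over $F'\otimes F_x$, and the claim follows from the two formulas for $r(\eta)$.

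For $x\ne0,\infty$, the right-hand side is $\frac12$ at $t=\pi^{-m}$ and $0$ elsewhere. Thus $\sum_x\inv_x(D_G\cup(c))=\frac12$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The two lemmas settle type $^2\!A$. Now take $n=d=4$. Then $SU(h)=\Spin(V)$, where $V$ is a skew-hermitian space of rank $3$ over the quaternion algebra $D_G$ (\cite[\S15]{KMRT}). Let $V_k$ be the sum of $V$ and $k-1$ hyperbolic planes. The group $G_k=PGO^+(V_k)$ is adjoint of type $^2\!D_{2k+1}$. Since $F'$ splits $D_G$, it has the same algebras $A_G$ and $D_G$. The image of $\eta$ in $H^1(F,\Spin(V_k))$ has the same Rost invariant. So its image $\xi_k\in H^1(F,G_k)$ is non-trivial, by the proof of (\ref{glob}).

By (\ref{loc}) and Hilbert 90, $\eta$ dies in $H^1(F_v,GO^+(V))$. The map $\Spin(V)\to G_k$ factors through $GO^+(V)$, if we let a similitude with multiplier $c$ act on each hyperbolic plane by $\diag(c,1)$. Hence $\xi_k$ is trivial over every $F_v$.
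\end{proof}

\end{document}
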